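\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\td}{\tilde d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{outline}{Outline}

\begin{document}

\title{Bartnik mass and the convergence of minimizing extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bartnik mass of a region is the infimum of the ADM masses of its admissible extensions, and minimizing sequences are expected to converge to static vacuum metrics. We construct such a convergent sequence for every mean-convex 3-ball of nonnegative scalar curvature and finite Bartnik mass, with no smallness or symmetry assumption. The convergence takes place outside of surfaces whose areas tend to that of the boundary of the region. The ADM mass of the limit equals the Bartnik mass, and up to a negligible set the limit extends to the zero set of the limiting capacitary potential. The main tools are a pseudolocality theorem for Ricci flows that are restarted arbitrarily often and a Hardy inequality for static manifolds.
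\end{abstract}

\maketitle

\section{Introduction}
The total mass of an asymptotically flat (AF) 3-manifold $(M,g)$ is its ADM mass
$$m(g)=\lim_{r\to\infty}\frac1{16\pi}\int_{|x|=r}(\partial_ig_{ij}-\partial_jg_{ii})\frac{x^j}{|x|}\,dA,$$
which is nonnegative if the scalar curvature $R$ is nonnegative \cite{SY}. Bartnik \cite{Ba} localized this quantity by minimizing it over the extensions of a given region. We use Bray's form of the non-degeneracy condition \cite{Br}; see \cite{J1} for a comparison of the variants.

\begin{definition}
An \emph{AF space} is a complete Riemannian manifold diffeomorphic to $\R^3$, with $R$ nonnegative and integrable, such that in a chart near infinity $\partial^k(g_{ij}-\delta_{ij})=O(|x|^{-q-k})$ for all $k$ and some $q>\frac12$. Let $\Omega$ be a compact Riemannian 3-ball with $R\ge0$ whose boundary $\Sigma$ has mean curvature $H>0$. An \emph{admissible extension} of $\Omega$ is an AF space containing $\Omega$ isometrically, in which every other surface enclosing $\Omega$ has area greater than $|\Sigma|$. The \emph{Bartnik mass} $m_B(\Omega)$ is the infimum of the ADM masses of admissible extensions.
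\end{definition}

Bartnik conjectured that the infimum is attained by a metric that is \emph{static vacuum} outside $\Omega$, i.e.\ $V\Ric=\nabla^2V$ and $\Delta V=0$ for some $V>0$. The direct approach is to show that a minimizing sequence converges outside the region to such a metric. This problem is among the motivations for the lower semicontinuity theorem of Jauregui and Lee \cite{JL} and for Jauregui's isocapacitary mass \cite{J2}. The difficulty is that bounded mass and $R\geq0$ give no control of curvature, distance or volume.

It is known that a minimizer is static if it exists \cite{Co,AJ}. Static extensions of nearly Euclidean data exist and are local minimizers, by work of An and Huang \cite{AH1,AH2}, and Anderson and Khuri \cite{AK} studied compactness for static extensions with controlled boundary data. On the other hand, minimizers with the prescribed boundary data need not exist: the examples of Mantoulidis and Schoen \cite{MS} develop long necks, and Anderson and Jauregui \cite{AJ} found further obstructions. When the mass tends to zero, Dong and Song \cite{DS} proved convergence to $\R^3$ after removing sets of small boundary area, as conjectured by Huisken and Ilmanen \cite{HI}. Our result is of this kind, for an arbitrary region.

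Recall that the \emph{capacitary potential} of a compact set $P$ is the function that vanishes on $P$, is harmonic outside $P$, and tends to $1$ at infinity.

\begin{thm}\label{main}
Let $\Omega$ be as above, with $m_B(\Omega)<\infty$. There exist admissible extensions $(M_j,g_j)$ with $m(g_j)\to m_B(\Omega)$, compact domains $P_j\supset\Omega$ with $|\partial P_j|\to|\Sigma|$, and a smooth connected static vacuum manifold $(N,g,V)$ with the following properties.
\begin{enumerate}[(i)]
\item $(M_j\setminus P_j,g_j)$ converges to $(N,g)$ in the pointed $C^0\cap W^{1,4}$ Cheeger--Gromov sense, and the capacitary potentials of $P_j$ converge to a harmonic function $\varphi:N\to(0,1)$ with $\inf\varphi=0$.
\item $N$ has an AF end, corresponding to the ends of the $M_j$, on which $V$ and $\varphi$ tend to $1$. Its ADM mass equals $m_B(\Omega)$.
\item If $d$ is the distance to the metric boundary of $N$, then for every $t>0$
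$$\int_{\{\varphi>t,\ d<1\}}d^{-3}\,dV<\infty.$$
\end{enumerate}
\end{thm}

Part (iii) says that the convergence does not stop before the zero set of $\varphi$. The integral would diverge if $\{\varphi>t\}$ contained a piece of boundary surface, a conical curve, or even one isolated conical point. Note also that no surface enclosing $\Omega$ has area less than $|\Sigma|$, so the areas of the $\partial P_j$ are asymptotically as small as possible. We do not claim that every minimizing sequence converges, or that $N$ attains the boundary data of $\Omega$.

The proof alternates short Ricci flows with nearly optimal changes of the metric away from $\Omega$. This yields almost minimizers with an $L^2$ curvature bound. The idea of alternating Ricci flow with mass-decreasing deformations, and the use of Perelman's energy on AF manifolds, are due to Haslhofer \cite{Has}. Producing static metrics as limits of metrics with $L^2$ curvature bounds is in the spirit of Anderson's work \cite{An1,An2}. Two further ingredients are needed. First, $\Omega$ must survive arbitrarily many alternations, and for this we extend Perelman's pseudolocality theorem \cite{P1}. Second, the $L^2$ bound degenerates as we approach the infimum. It is replaced in the limit by a scale-invariant Hardy inequality, applied to the capacitary potential.

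\begin{outline}
Section \ref{sec_pre} collects background material, and section \ref{sec_pl} contains the pseudolocality theorem. The almost minimizers are built in section \ref{sec_states}, and their Euler--Lagrange equation is derived in section \ref{sec_el}. The Hardy inequality is in section \ref{sec_hardy}. Theorem \ref{main} is proved in section \ref{sec_proof}, and section \ref{sec_conj} states two conjectures.
\end{outline}

\section{Definitions and lemmas}\label{sec_pre}

\subsection{Harmonic functions}
Let $P$ be a smooth compact domain with connected boundary in an AF space, with potential $\varphi$ and capacity $c=\frac1{4\pi}\int|\nabla\varphi|^2$. Miao \cite{Mi} proved that $3\int_{\partial P}|\nabla\varphi|^2\le4\pi+\int_{\partial P}H|\nabla\varphi|$ and that
\begin{equation}\label{miao}
\mathcal B(t)=\frac1{1-t}\Big[4\pi-\frac1{(1-t)^2}\int_{\{\varphi=t\}}|\nabla\varphi|^2\Big]\nearrow\frac{4\pi m}{c}\qquad\text{as }t\nearrow1.
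\end{equation}
His topological hypothesis is used only to make regular level sets connected. That holds here, since both sides of a level set are connected subsets of $\R^3$. The value of the limit is an asymptotic computation, valid on any AF end. Together with the capacity bound of Bray and Miao \cite{BM}, these results give
\begin{equation}\label{phi3}
\int|\nabla\varphi|^3\le C\Big(1+\int_{\partial P}H^2\Big),\qquad c^2\le C|\partial P|\Big(1+\int_{\partial P}H^2\Big).
\end{equation}

\begin{lemma}\label{bkks}
Every AF space carries a Lipschitz function $0\le\vartheta\le1$, equal to $1$ near infinity, such that $\int|\nabla\vartheta|^2\le Cm$ and $\vol(E)\le C|\partial E|^{3/2}$ for all bounded $E\subset\{\vartheta>0\}$.
\end{lemma}
\begin{proof}
Let $\mathbf u=(u^1,u^2,u^3)$ be harmonic coordinates on the exterior region, with Neumann conditions on the outermost minimal surface. By \cite{BKKS}, $\int|\nabla^2u^i|^2/|\nabla u^i|\le16\pi m$. Let $\vartheta$ be a cutoff function of $d\mathbf u$, supported where $d\mathbf u$ is within $\frac12$ of an orientation-preserving isometry. It vanishes near the minimal surface. The multiplicity of $\mathbf u|_E$ is an integer-valued function on $\R^3$ with integral at least $c\vol(E)$ and total variation at most $C|\partial E|$. Apply the Euclidean Sobolev inequality to it.
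\end{proof}

\subsection{Ricci flow with surgery}
Perelman's flow with surgery \cite{P2,KL} exists on AF spaces, and it preserves $R\ge0$, asymptotic flatness and the mass \cite{Li}. On a bounded time interval there is a scale $r$, depending on the initial metric, such that points with $R\ge r^{-2}$ have canonical neighborhoods. The parameter $\delta$, and then the surgery radius $h$, may be taken as small as we like. There are $O(h^{-3})$ surgeries. Each attaches a cap to a horn of necks, along which the curvature scale grows from $h$ to about $\delta r$ and $R^{-3/2}|\nabla R|$ is as small as we like.

Just after a surgery, let $\mathbf d$ be the distance, in the metric $Rg$, from the caps together with the adjacent halves of their $\delta$-necks. Truncate $\mathbf d$ so that it is constant outside the horns, and put $\chi=\tanh(\mathbf d/4)$. If $h$ is small then $1-\chi\le h^{10}$ outside the horns. Since $|\nabla(\chi v)|^2\le|\nabla v|^2+v^2|\nabla\chi|^2/(1-\chi^2)$, we have for every function $v$ and $0<b\le4$
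\begin{equation}\label{ims}
b|\nabla(\chi v)|^2+R\chi^2v^2\le b|\nabla v|^2+Rv^2-\tfrac12R(1-\chi^2)v^2 .
\end{equation}
The function $\chi v$ may be regarded as a function on the manifold just before the surgery.

\subsection{The energy}
Fix a small $\alpha>0$ and define
$$\lambda(g)=\inf\Big\{\int\alpha|\nabla v|^2+Rv^2\ :\ v\to1\text{ at infinity}\Big\}.$$
The minimizer $w$ satisfies $\alpha\Delta w=Rw$ and $0<w\le1$. With $8$ in place of $\alpha$, the infimum is $16\pi$ times the mass lost in passing to the scalar-flat conformal metric. Hence $0\le\lambda\le16\pi m$. For a conformal factor $u\to1$, a change of variable gives
\begin{equation}\label{conf}
\lambda(u^4g)=\inf_v\int\Big(\alpha|\nabla v|^2+Rv^2-(8-\alpha)\frac{\Delta u}uv^2\Big)-\alpha\lim_{r\to\infty}\int_{|x|=r}\partial_ru .
\end{equation}

\begin{lemma}\label{lam}
Between surgeries, $\frac{d\lambda}{dt}\ge c\alpha\int(w^2|\Ric|^2+|\nabla w|^4)$. The total decrease of $\lambda$ at surgeries tends to $0$ with $h$.
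\end{lemma}
\begin{proof}
Write $w^2=e^{-F}$. The energy is $\frac\alpha4\int(|\nabla F|^2+R)e^{-F}+(1-\frac\alpha4)\int Re^{-F}$, so Perelman's computation \cite{P1,Has} gives
$$\frac{d\lambda}{dt}=\int\Big(\frac\alpha2|\Ric+\nabla^2F|^2+\Big(2-\frac\alpha2\Big)|\Ric|^2\Big)e^{-F}.$$
Integrating by parts, $\int|\nabla F|^4e^{-F}\le C\int|\nabla^2F|^2e^{-F}$, and the first claim follows. At a surgery, use $\chi w/\chi(\infty)$ as a test function before the surgery. By \eqref{ims} the loss is $O(h^{10})$.
\end{proof}

\section{Pseudolocality for broken flows}\label{sec_pl}
Let $S$ be a compact connected subset of an AF space, and let $d$ be the distance from $S$ at time $t$. A \emph{broken flow with step $\tau$} is a finite succession of Ricci flows with surgery, each lasting between $\tau/2$ and $\tau$. At each \emph{restart} the current manifold is replaced by an arbitrary AF space in which $\{d\le2\}$ is unchanged. We always follow the component containing $S$.

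\begin{prop}\label{pl}
There are universal constants $\Lambda,T_0$ with the following property. Suppose that initially $|\Rm|\le1$ and the injectivity radius is at least $1$ on $\{d\le3\}$, and that the total duration is $T\le T_0$. Suppose also that in each step $\delta$ and $h$ are small enough in terms of $\tau$ and the initial metric of that step. Then no surgery occurs in $\{d\le1\}$, and $|\Rm|\le\Lambda/t$ there.
\end{prop}

The point is that the constants do not depend on the number of restarts.

\begin{proof}
We fix $\Lambda$ in Step 4, and then take $T_0$ small. By continuity we may assume $|\Rm|\le2\Lambda/t$ on $\{d\le\frac12\}$ up to the time under consideration. By \cite[Lemma 8.3]{P1}, the function $\hat d=d+C(\Lambda)\sqrt t$ then satisfies $(\partial_t-\Delta)\hat d\ge0$ on $\{d\ge\frac12\}$. Going backward through a surgery, $d$ does not increase on the support of $\chi$. For a density $u\ge0$ write $\F(u)=\int4|\nabla\sqrt u|^2+Ru$.

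\emph{Step 1: a killed conjugate heat flow.} Let $u$ be a probability density at time $t_0$, supported in $\{\hat d\le b\}$ with $1\le b\le1.7$, and with $\F(u)\le C/\theta_0$, where $\theta_0\le T$. Put $\theta=\theta_0+t_0-t$. We call $(t_0,\theta_0)$ \emph{$k$-admissible} if $\delta r\le\theta^k$ at every surgery before $t_0$. Assume $4$-admissibility.

Let $Q$ be a nondecreasing function of $\hat d$, with $\sqrt Q$ Lipschitz, that vanishes for $\hat d\le1.8$, equals $(1.9-\hat d)^{-4}$ for $1.85\le\hat d\le1.9-\epsilon$, and is constant afterwards. Evolve $u$ backward in time by
$$\partial_\theta u=\Delta u-Ru-Qu .$$
At a surgery multiply $\sqrt u$ by $\chi$. At a restart, and at time $0$, multiply it by a cutoff that passes from $1$ to $0$ on $\{1.95\le\hat d\le2\}$.

For nondecreasing $\phi=\phi(\hat d)$, constant on $\{\hat d\le1\}$, we have $\frac d{d\theta}\int u\phi\le\int u(\phi''-Q\phi)$, with no upward jumps. The choice $(\log\phi)'=\frac14\sqrt Q$ shows that $\int uQ^4\le C$ and that the mass in $\{\hat d\ge1.95\}$ is $O(e^{-c/\epsilon^2})$. There are finitely many restarts, so their effect on all the quantities below vanishes as $\epsilon\to0$, and we ignore it. The choice $\phi=\cosh((\hat d-b)_+/\sqrt\theta)$, with $\theta$ frozen at its final value, and the Cauchy--Schwarz inequality give
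\begin{equation}\label{tail}
\int_{\{\hat d\ge b+0.05\}}u\,(1+Q^2)\le Ce^{-c/\sqrt\theta}.
\end{equation}
Since $R\ge0$ and $\int u\le1$, Perelman's formula gives
\begin{equation}\label{fisher}
\frac{d\F}{d\theta}\le-\frac23\F^2-\int\Big(Q\frac{|\nabla u|^2}u+2\langle\nabla Q,\nabla u\rangle\Big)\le-\frac23\F^2+\int u\frac{|\nabla Q|^2}Q\le-\frac23\F^2+1 .
\end{equation}
By \eqref{ims}, $\F$ does not increase at surgeries. Hence $\F\le C/\theta$. Also by \eqref{ims}, the mass removed from a horn is at most $C(\delta r)^2$ times the drop in $\F$, while the mass removed elsewhere is negligible for small $h$. With \eqref{tail}, the total mass lost while the scale runs from $\theta$ to $2\theta$ is $O(\theta)$.

\emph{Step 2: a crude volume bound.} We claim there is $C_1$ such that no density as in Step 1 is supported in a set of volume $\theta_0^{C_1}$. Otherwise, all but $\theta_0$ of its mass lies where $u\ge\theta_0^{1-C_1}$. Let $\beta$ increase from $0$ on $(-\infty,2]$ to $1$ on $[C_1-1,\infty)$, with $|\beta'|+|\beta''|\le C/C_1$, and put
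$$B=\int u\,\beta\Big(\frac{\log u}{\log(1/\theta_0)}\Big).$$
Apart from $C$ times the mass lost, $B$ changes at a rate of at most $C\F/(C_1\log(1/\theta_0))$. Since $\int\F\,d\theta\le C\log(1/\theta_0)$, we have $B\ge\frac12$ at time $0$ if $C_1$ is large. But at time $0$ the Sobolev inequality gives $\int u^3\le C\theta_0^{-3}$, so $B\le C\theta_0$. This proves the claim.

\emph{Step 3: the entropy bound.} Put $L=\theta^{-3C_1}$. Let $\Theta(u)=-u\log u$ for $u\le L$, continued linearly for $u\ge L$, and set
$$\W=\theta\F(u)+\int\Theta(u)-\tfrac32\log(4\pi\theta)-3 .$$
We claim that $\W\ge-0.1$ at $t_0$, if $b\le1.6$ and $(t_0,\theta_0)$ is $10$-admissible.

First, $\int(u-L)_+\le C\sqrt\theta$ at every scale $\theta$. Indeed, let $v$ be the function $(\sqrt u-\frac12\sqrt L)_+$, cut off on $\{1.65\le\hat d\le1.7\}$. Its support has volume at most $4/L$, and $\F(v^2)\le C/\theta$. If $\int v^2\ge\sqrt\theta$, then the normalization of $v^2$ contradicts Step 2 at the scale $\theta^2$, which is $4$-admissible. Now use \eqref{tail} for the part that was cut off.

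Next, up to $C\log(1/\theta)$ times the rate of loss of mass,
$$\frac d{d\theta}\int\Theta(u)\le\F+\frac{3C_1}\theta\int(u-L)_+ .$$
Combining this with \eqref{fisher}, up to the same loss term,
$$\frac{d\W}{d\theta}\le-\frac2{3\theta}\Big(\theta\F-\frac32\Big)^2+\frac C{\sqrt\theta}.$$
The errors integrate to $o(1)$ as $T\to0$. At time $0$ the density is supported in a region of bounded geometry, $\theta\le2T$, and $\Theta(u)\ge-u\log u$. The logarithmic Sobolev inequality then gives $\W\ge-o(1)$. The claim follows.

\emph{Step 4: the curvature bound.} At $10$-admissible scales, Step 3 excludes collapsed balls of bounded curvature in $\{d\le1.55\}$. It also excludes regions close to a quotient of the round sphere or cylinder, since these carry densities with $\W<-0.2$. We use this in the following form. Suppose that from time $t'$ onward the curvature scale in $\{d\le b'\}$, $b'\le1.5$, is $10$-admissible and much larger than the surgery radius. Then
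\begin{equation}\label{pick}
|\Rm|\le\frac\Lambda{t-t'}\qquad\text{on }\{d\le b'-0.05\},
\end{equation}
for a universal $\Lambda$. For otherwise, Perelman's point selection \cite[\S10.1]{P1} produces in the limit $\Lambda\to\infty$ a $\kappa$-solution, and its asymptotic soliton is one of the excluded quotients.

Consider a step starting at time $t_k$. Decrease $r$ so that $R<r^{-2}$ on $S$ for $t\ge t_k+\tau^2$, and during the whole step if it is the first. Require $\delta r\le\min(r,\tau)^{100}$. Then all scales $\theta_0\ge\tau^4$ are $10$-admissible. So are the scales $\theta_0\ge r^3$, if $t_0\ge t_k+\tau^2$ or the step is the first. At such times $R<r^{-2}$ on $\{d\le1.5\}$, since otherwise a geodesic from $S$ would pass through a canonical neighborhood of scale $r$, which contains a neck. Thus \eqref{pick} holds with $b'=1.5$ and $t'=t_k+\tau^2$, and with $t'=0$ in the first step. In particular, the proposition is proved for flows with no restart.

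At a restart we now have $|\Rm|\le C/\tau$ on $\{d\le1.4\}$, and no collapsing. Apply the case of no restart, rescaled, to balls of radius $c\sqrt\tau$. By Chen's local estimate \cite[Theorem 3.1]{Ch}, the curvature on these balls remains at most $C/\tau$ for the next time interval of length $2\tau^2$. Altogether $|\Rm|\le C\tau^{-2}$ on $\{d\le1.3\}$ at all times. These curvature scales are $10$-admissible, so \eqref{pick} applies with $t'=0$.
\end{proof}

\section{Almost minimizers with an $L^2$ curvature bound}\label{sec_states}
In this section and the next, $\alpha$ is fixed. A constant is called \emph{uniform} if it depends only on $\Omega$. Other constants may depend on $\alpha$, but not on the parameters $\ell$ and $n$ introduced below. We put $\gamma=a/4$, where $a$ is the universal exponent of Proposition \ref{hardy}.

\subsection{A collar}
Choose an admissible extension $g_0$ with $m(g_0)<m_B+\alpha$. Let $\Omega_s$ be the $s$-neighborhood of $\Omega$ and $\Sigma_s$ its boundary. We may assume $R>0$ on $\Omega_{s_0}\setminus\Omega$ for a small $s_0$: multiply $g_0$ by $(1-\epsilon\phi(\varphi_0))^4$, where $\varphi_0$ is the potential of $\Omega$ and $\phi$ is convex and flat at $0$. If $s_0$ is small, the $\Sigma_s$, $s\le s_0$, are mean-convex and outward-minimizing, with area at most $|\Sigma|+\alpha$ and with $\int H^2$ uniformly bounded. Put $s_*=s_0/8$ and
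$$A(g)=\inf\{|\partial E|_g:\ E\supset\Omega_{s_*}\text{ bounded}\}.$$

There is $\epsilon_0>0$ such that every AF space containing $(\Omega_{2s_*},g_0)$ with $A\ge|\Sigma_{s_*}|-\epsilon_0$ is admissible. Indeed, if $E$ is the strictly minimizing hull of $\Omega$, then submodularity of perimeter gives $|\partial(E\cap\Omega_{s_*})|\le|\Sigma|+\epsilon_0$. Since the collar is mean-convex, $E\cap\Omega_{s_*}\setminus\Omega$ has volume $O(\epsilon_0)$. By the density estimates $E$ lies in $\Omega_{s_*/2}$, and so $E=\Omega$.

\begin{lemma}\label{area}
Along a Ricci flow with surgery whose metrics are uniformly smooth on $\Omega_{3s_*}$, and with $A$ initially bounded below, $A$ decreases at a bounded rate for a definite time. During this time $\Omega$ is not separated from infinity.
\end{lemma}
\begin{proof}
We follow Hamilton's argument for minimal disks \cite{Ham}. A minimizer $E$ and its complement are connected, so $\partial E$ is connected. It is a $C^{1,1}$ surface \cite[Theorem 1.3]{HI}, stable and minimal away from $\Omega_{s_*}$, and its second fundamental form $\mathrm{II}$ is bounded in $\Omega_{2s_*}$. For almost every $t$, the Gauss equation gives
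$$-A'(t)=\int_{\partial E}\big(2K+\Ric(\mathbf n,\mathbf n)+|\mathrm{II}|^2-H^2\big).$$
This is bounded above by Gauss--Bonnet and the stability inequality, applied with a test function that vanishes near $\Omega_{s_*}$ and equals $1$ outside $\Omega_{2s_*}$. A surgery neck cannot separate $\Omega$ from infinity, as its cross-section has area $O(h^2)$. After a surgery, $\partial E$ avoids the caps: crossing a $\delta$-neck costs area $ch^2/\delta$, whereas cutting $E$ off at a cross-section costs $O(h^2)$. So $A$ does not drop at surgeries.
\end{proof}

\subsection{Selection}
Define $\J=m-\kappa\lambda$, where $\kappa=\alpha/1000$.

\begin{prop}\label{states}
For every small $\ell>0$ there is $s\in(s_0/2,s_0]$, and for every $n$ an AF space $(M_n,g_n)$, with the following properties. It contains a copy of $\Omega'=\Omega_{s-4\ell}$ on which $g_n$ is $O(\ell^\gamma)$-close to $g_0$ in $C^2$. Its mass is at most $m_B+C\alpha$, with $C$ uniform, and
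\begin{equation}\label{Dbound}
\int_{M_n}\big(w^2|\Ric|^2+|\nabla w|^4\big)\le D:=C\ell^{-1-\gamma}.
\end{equation}
Moreover, let $g'$ be any AF space that agrees with $g_n$ on $\Omega'$ and has $A(g')\ge A(g_n)$.
\begin{enumerate}[(a)]
\item $\J(g')\ge\J(g_n)-C\ell$, and $g'$ can be made into an admissible extension by a small change inside $\Omega'$.
\item If $g'$ agrees with $g_n$ on the $4\ell$-neighborhood of $\Omega'$, then $\J(g')\ge\J(g_n)-C/n$.
\end{enumerate}
\end{prop}
\begin{proof}
For $s\in[s_0/2,s_0]$, let $\mathcal C(s)$ be the class of AF spaces that contain $(\Omega_s,g_0)$ and have $A\ge|\Sigma_{s_*}|-\epsilon_0(s_0-s)/s_0$. They are admissible. The function $I(s)=\inf_{\mathcal C(s)}\J$ is nondecreasing and lies between $0$ and $m(g_0)$. Hence we can choose $s$ with $I(s)-I(s-5\ell)\le C\ell$.

Put $T=\ell^{2+\gamma}$, $\tau=T/n$ and $S=\Omega_{s-3\ell}$. Let $\mathcal C_0=\mathcal C(s)$. Let $\mathcal C_{k+1}$ consist of all spaces obtained from a member of $\mathcal C_k$ by one flow step, followed by any replacement that keeps the $2\ell$-neighborhood of $S$ and does not decrease $A$.

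For $k\le n$, Proposition \ref{pl} applies at scale $\ell$, so the flow is smooth on $S$ with $|\Rm|\le\Lambda/t$. By \cite[Theorem 3.1]{Ch}, $|\Rm|\le C\ell^{-2}$ at depth $\ell/4$ in $S$. Then $(\partial_t-\Delta)|\Rm|\le C\ell^{-2}|\Rm|$ there, and a barrier decaying at the rate $T^{-1/2}\gg\ell^{-1}$ gives $|\Rm|\le C$ at depth $\ell/2$. By Shi's estimates, at depth $x\ge\ell$ in $S$,
\begin{equation}\label{close}
|\nabla^i(g-g_0)|\le C_iTx^{-i}.
\end{equation}
By Lemma \ref{area}, $A$ has dropped by at most $CT$.

Now interpolate between $g$ and $g_0$ on $\Omega_{s-4\ell}\setminus\Omega_{s-5\ell}$. The scalar curvature there changes by $O(\ell^\gamma)$, so it remains positive. The mass is unchanged, $A$ changes by $O(T)$, and $\lambda$ changes by $O(T/\ell)$, by \eqref{close}. So the result lies in $\mathcal C(s-5\ell)$. This applies to any metric that agrees with $g$ on $\Omega'$ and has no smaller $A$. Every such metric therefore has $\J\ge I(s)-C\ell$.

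By Lemma \ref{lam}, $\inf_{\mathcal C_k}\J$ is nonincreasing in $k$. Its total drop is at most $C\ell$, so for some $k<n$ it drops by at most $C\ell/n$ from $k$ to $k+1$. Flow a member of $\mathcal C_k$ that is within $\ell/n$ of the infimum, with $h$ very small. At some time in $[\tau/2,\tau]$ we have $\kappa\,d\lambda/dt\le C\ell/T$. Let $g_n$ be the metric at that time. Then \eqref{Dbound}, (a) and (b) hold, and the mass bound follows from $\lambda\le16\pi m$.
\end{proof}

\subsection{The enlarged region}
Let $\xi$ be the weak inverse mean curvature flow of $\Omega'$ in $M_n$ \cite{HI}. Its level sets are connected and their Hawking mass is monotone. By smoothing a level set between $\alpha$ and $2\alpha$, we obtain a smooth domain $P=P_n\supset\{\xi\le\alpha\}$ with connected boundary such that
$$|\partial P|\le|\Sigma|+C\alpha,\qquad\int_{\partial P}H^2\le C,$$
with $C$ uniform. Outside the minimizing hull $E_0$ of $\Omega'$, the field $e^{-\xi}\mathbf n$ is divergence-free, where $\mathbf n$ is the normal of the flow. Hence $\int_{\partial E}e^{-\xi}\ge|\partial(E\cap E_0)|\ge A(g_n)$ for $E\supset\Omega_{s_*}$. Therefore
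\begin{equation}\label{rule}
g'=g_n\text{ on }P,\quad g'\ge e^{-\alpha}g_n\qquad\Longrightarrow\qquad A(g')\ge A(g_n).
\end{equation}
Let $\varphi$ be the potential of $P$ and $d_P$ the distance from $P$. By \eqref{phi3}, $\int|\nabla\varphi|^2$ and $\int|\nabla\varphi|^3$ are uniformly bounded. Define
$$\omega=(\varphi-\alpha-w)_+,\qquad f=\min(\varphi-\alpha,w)=\varphi-\alpha-\omega .$$

\begin{lemma}\label{harvest}
$\int|\nabla\omega|^2\le C\ell$.
\end{lemma}
\begin{proof}
Let $\varsigma=\zeta Rw/\alpha$, where $0\le\zeta\le1$ has compact support in $\{\varphi>\alpha/2\}$. Solve $-\Delta z=\varsigma$ outside $P$, with $z=0$ on $P$ and at infinity. Since $\Delta w=Rw/\alpha$ and $0<w\le1$, we have $0\le z\le1$. Put $u=1-\epsilon z$ with $\epsilon=\alpha/16$. Then $Ru-8\Delta u\ge0$, and the concave corner along $\partial P$ can be smoothed from the outside. The metric $u^4g_n$ satisfies \eqref{rule}. Its mass is smaller by $\frac\epsilon{2\pi}\int\varphi\varsigma\ge\frac{\epsilon\alpha}{4\pi}\int\varsigma$. By \eqref{conf}, its energy $\lambda$ is smaller by at most $8\epsilon\int\varsigma$. Proposition \ref{states}(a) gives $\int\varsigma\le C\ell$. Finally, $\int|\nabla\omega|^2=\int\omega Rw/\alpha$.
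\end{proof}

The set protected in Proposition \ref{states}(b) may protrude from $P$. The next lemma bounds the protruding part. Put $Z=\{w\le\alpha\}$.

\begin{lemma}\label{tube}
For $0<r'\le r$ and any finite set $X$,
\begin{align}
\vol\{d_P\le r,\ \min(\varphi,w)\ge2\alpha\}&\le C(r^3+Dr^4),\label{tubeP}\\
\vol\{d(\cdot,X\cup Z)\le r,\ w\ge2\alpha\}&\le CDr^4+C(r/r')^3\vol\{d(\cdot,X)\le r'\}.\label{tubeZ}
\end{align}
\end{lemma}
\begin{proof}
Let $\varrho$ be the distance from $P\cup Z$, respectively from $X\cup Z$. We integrate along minimizing geodesics from this set, with area element $Y(\varrho)$. Put $\varrho_0=2/H_+$ if the geodesic starts on $\partial P$, and $\varrho_0=0$ otherwise. Let $\psi=(\Delta\varrho-2/(\varrho+\varrho_0))_+$. As in Petersen and Wei \cite{PW}, multiplying the Riccati inequality by $\psi^2Y$ gives $\int\psi^4Y\le C\int|\Ric|^2Y$.

On an interval $[\varrho_1,\varrho]$ with $\int\psi\le1$, the quotient $Y/(\cdot+\varrho_0)^2$ is nonincreasing up to a factor $e$. So by H\"older's inequality, for any $F\ge0$,
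$$Y(\varrho)\Big(\int_{\varrho_1}^\varrho F\Big)^4\le C\varrho^3\int F^4Y .$$
Consider a point of the set to be measured, at distance $\varrho\le r$. If $\int_0^\varrho\psi>1$, take $F=\psi$ on an interval where its integral is $1$. Otherwise there are four cases.
\begin{itemize}
\item The geodesic starts on $Z$. Take $F=|\nabla w|$, whose integral is at least $\alpha$.
\item It starts on $\partial P$, and $\varrho_0\le r$. Then $Y(\varrho)\le Cr^2H^2$.
\item It starts on $\partial P$, and $\varrho_0>r$. Then $Y\ge cY(\varrho)$ on $[0,\varrho]$. Since $\varphi$ increases by at least $2\alpha$, we get $Y(\varrho)\le Cr^2\int|\nabla\varphi|^3Y$.
\item It starts on $X$. Compare $Y(\varrho)$ with the values of $Y$ on $[0,r']$.
\end{itemize}
Integrate in $\varrho$ and over the geodesics, using \eqref{phi3} and \eqref{Dbound}.
\end{proof}

\subsection{A base point}
Put $O_n=\{d_P>4\ell,\ w>\alpha\}$. Let $\rho(x)$ be the supremum of the radii of Euclidean balls that admit a $1.01$-bi-Lipschitz embedding into $O_n$ centered at $x$. This function is continuous, vanishes off $O_n$, and tends to infinity at infinity. For a large uniform $K$, choose $p_n$ with $\rho(p_n)=K$ that is joined to infinity by a path on which $\rho\ge K$.

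\begin{lemma}\label{base}
There is a set $E_n\subset\{f\ge\frac14\}$ of uniformly bounded perimeter, whose bounded subsets satisfy $\vol\le C|\partial|^{3/2}$, and which fills most of $B(p_n,K/2)$. Moreover, every function $\phi$ that decays at infinity satisfies $\int_{B(p_n,K/2)}\phi^2\le C\int|\nabla\phi|^2$, and $\int_{E_n}(1-\varphi)^6\le C$. The constants are uniform.
\end{lemma}
\begin{proof}
Let $\Psi=\vartheta\,\eta(f)$, where $\eta$ increases from $0$ to $1$ on $[\frac14,\frac12]$. For small $\ell$ its Dirichlet energy is uniformly bounded. By Lemma \ref{bkks}, the Sobolev inequality holds for decaying functions that vanish where $\Psi$ does. So $\Psi(1-\Psi)$ and $\Psi(1-\varphi)$ are bounded in $L^6$. By the coarea formula, some superlevel set $E_n=\{\Psi>\text{const}\}$, with the constant in $(\frac13,\frac23)$, has bounded perimeter.

On the balls $B(x,K/2)$ with $\rho(x)\ge K$, the Poincar\'e inequality shows that $\Psi$ is close on average to $0$ or to $1$. By continuity along the path, it is close to $1$ on the ball at $p_n$. If a decaying $\phi$ had average $1$ on this ball and very small energy, the Sobolev inequality for $\Psi\min(|\phi|,1)$ would bound $K$ from above. So for large $K$ the average of $\phi$ is controlled by its energy, and the Poincar\'e inequality finishes the proof.
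\end{proof}

\section{The Euler--Lagrange equation}\label{sec_el}
We now let $n\to\infty$ with $\alpha$ and $\ell$ fixed. On $O_n$ the curvature is bounded in $L^2$. Suppose a small ball $B(x,r)\subset O_n$ has volume at least $C_2r^4$, where $C_2=C_2(\alpha,D)$ is large. Then the balls inside $B(x,r/4)$ have volume ratios bounded below \cite{PW}, and hence the $W^{2,2}$ harmonic radius is bounded below there \cite{An2}. Consider the component containing $p_n$ of the set where the harmonic radius and the distance to $\partial O_n$ are at least $\epsilon$. Taking a pointed limit and letting $\epsilon\to0$ gives a connected manifold $(G,g)$. The metrics converge weakly in $W^{2,2}$, and so in $C^0\cap W^{1,4}$. The functions $w,\varphi,f,\omega,d_P$ and the sets $E_n$ converge as well.

A point of the metric boundary of $G$ is a limit of points $q_n$ of one of three kinds: $d_P(q_n)\to4\ell$; or $d(q_n,Z)\to0$; or $\limsup_n\vol B(q_n,r)\le C_2r^4$ for all small $r$. We call the last two kinds \emph{exceptional}. Apply \eqref{tubeZ} with $X$ a finite set of points of the third kind, and let $n\to\infty$ and then $r'\to0$. This gives
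\begin{equation}\label{exc}
\vol\{x\in G:\ w(x)>2\alpha,\ x\text{ is within }r\text{ of the exceptional boundary}\}\le CDr^4 .
\end{equation}
By Lemma \ref{base} and the connectedness of $G$, for each compact $K_1\subset G$ we have, independently of $n$,
\begin{equation}\label{coercive}
\|\phi\|_{W^{1,2}(K_1)}^2\le C(K_1)\int_{M_n}|\nabla\phi|^2\qquad\text{for decaying }\phi.
\end{equation}

\begin{prop}\label{el}
$(G,g)$ is smooth, and there are a function $W>0$ and a constant $\beta\ge0$ with $\beta w^2\le W$ such that
\begin{equation}\label{astatic}
R=0,\qquad\Delta w=0,\qquad\nabla^2W-(\Delta W)g-W\Ric=\alpha\beta\big(dw^2-\tfrac12|\nabla w|^2g\big).
\end{equation}
\end{prop}
\begin{proof}
Fix connected smooth domains $K_1\Subset K_2\Subset G$ and a ball $B\subset K_1$. For a symmetric 2-tensor $k$ with compact support in $K_1$, let $Lk$ be the linearized scalar curvature and put
$$\lambda'(k)=\int w^2Lk+\tfrac12(\tr k)(Rw^2+\alpha|\nabla w|^2)-\alpha k(\nabla w,\nabla w).$$
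In $L^2(K_1)\times\R$, consider the convex cone of all pairs $(Lk+bR-q,\ \lambda'(k)-b')$, where $b,b'\ge0$ are constants and $q\ge0$ is a function. We claim that its closure does not contain $(1_B,\Gamma)$ if $\Gamma$ is large.

Otherwise there are $k$ and $b$ with $\lambda'(k)\ge\Gamma-1$ and $Lk+bR\ge1_B-e$, where $\|e\|_{L^2}$ is as small as we like. Transplant $k$ to $M_n$. For small $t>0$,
$$R(g_n+tk)\ge t(1_B-e_n),$$
where $e_n$ is supported in $\overline{K_1}$ and is the sum of $e$, a weakly null sequence, and a term that is $O(t)$ in $L^2$. In the metric $g_n+tk$, solve $8\Delta u=t(1_B-e_n)u$ on $K_2$ with $u=1$ on $\partial K_2$. For small $t$ and large $n$, the function $(1-u)/t$ is locally uniformly close to the positive solution of $-8\Delta\psi=1_B$ with zero boundary values. So $u<1$ on a surface enclosing $K_1$, and hence between that surface and $\partial K_2$, where $u$ is harmonic.

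Extend $u$ by $1$ and smooth the concave corner. Then $g'=u^4(g_n+tk)$ has $R\ge0$, has the same mass as $g_n$, and satisfies \eqref{rule}. By \eqref{conf} and \eqref{coercive},
$$\liminf_{n\to\infty}\big(\lambda(g')-\lambda(g_n)\big)\ge t(\Gamma-C)-O(t^2),$$
where $C$ does not depend on $k$. For $\Gamma>C$ this contradicts Proposition \ref{states}(b).

By the Hahn--Banach theorem there is a nonzero pair $(V,\beta)$ with $V\ge0$, $\beta\ge0$, $VR=0$, and $\int V\,Lk+\beta\lambda'(k)=0$ for all $k$. With $W=V+\beta w^2$ this reads
$$\nabla^2W-(\Delta W)g-W\Ric=\beta\big(\alpha\,dw^2-\tfrac12(\alpha|\nabla w|^2+Rw^2)g\big).$$
Taking the trace and using $\alpha\Delta w=Rw$,
$$-2\Delta V=\beta\Big(\big(4-\tfrac\alpha2\big)|\nabla w|^2+\big(\tfrac4\alpha-\tfrac12\big)Rw^2\Big)\ge0 .$$
If $V\not\equiv0$, then $V>0$ and so $R=0$. If $V\equiv0$, then $\beta>0$, and the display again gives $R=0$. This proves \eqref{astatic} on $K_1$. In harmonic coordinates the system is elliptic, so the solution is smooth. Normalize $W$ at the base point and exhaust $G$, using the Harnack inequality.
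\end{proof}

Let $S\subset G$ be an embedded sphere. For large $n$ it separates $M_n$, and the connected set $\{d_P\le4\ell\}$ lies on one side. We call the other side, and its part in $G$, the \emph{free side}.

\begin{lemma}\label{minp}
If $w\ge3\alpha$ on $S$, then $w>2\alpha$ on the free side of $S$ in $G$.
\end{lemma}
\begin{proof}
On the free side in $M_n$ put $u=F(w)$, and put $u=1$ elsewhere. Here $F$ is concave, equal to $1$ on $[\frac52\alpha,1]$, and has a small positive derivative on $[0,\frac52\alpha)$. Then $u^4g_n$ has $R\ge0$, has the same mass as $g_n$, and satisfies \eqref{rule}. Let $b=(8-\alpha)/\alpha$ and $v_0=wu^{-b}$. A computation gives
$$\Big(-\alpha\Delta+R-(8-\alpha)\frac{\Delta u}u\Big)v_0=qv_0,$$
$$q=\alpha b\big(2\langle\nabla\log w,\nabla\log u\rangle-(b+1)|\nabla\log u|^2\big)\ge cF'(w)|\nabla w|^2 .$$
Since $v_0=w$ near infinity, \eqref{conf} yields
$$\lambda(u^4g_n)-\lambda(g_n)=\inf_{y\to1}\int v_0^2\big(\alpha|\nabla y|^2+qy^2\big).$$
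If the lemma fails, then the limit of $q$ is positive on an open subset of $G$. Apply \eqref{coercive} to $\phi=w(y-1)$, noting that $\int|\nabla\phi|^2\le\int w^2|\nabla y|^2$. We find that the infimum is bounded below independently of $n$. This contradicts Proposition \ref{states}(b).
\end{proof}

\section{A Hardy inequality for static manifolds}\label{sec_hardy}
In this section $(G,g,W,w)$ is any connected oriented solution of \eqref{astatic} with $w>0$, $\beta w^2\le W$, and $\alpha\ge0$ sufficiently small. For $\alpha=0$ we take $w=1$, and $G$ is static vacuum. All constants are universal.

Put $U=\log W$ and $\tilde g=W^2g$. In the metric $\tilde g$ the system reads
\begin{equation}\label{tilde}
\widetilde\Ric=2\,dU^2+O(\alpha)|d\log w|^2,\qquad\tilde\Delta U=O(\alpha)|d\log w|^2,\qquad\tilde\Delta w=\langle dU,dw\rangle .
\end{equation}
Let $\td$ be the $\tilde g$-distance to the metric boundary, and put $\rr=\td/W$. If $\td$ is finite, each point is the endpoint of a \emph{segment}: a unit-speed $\tilde g$-geodesic that issues from the boundary, along which $\td$ increases at unit rate. For $\alpha=0$, the first estimate below is Anderson's \cite{An1}.

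\begin{lemma}\label{curv}
In the metric $\tilde g$ we have $|\Rm|+|dU|^2+|d\log w|^2\le C\td^{-2}$. If $y$ follows $x$ on a segment, then
\begin{equation}\label{grow}
\rr(y)/\rr(x)\ge c\,\big(\td(y)/\td(x)\big)^{1/3}.
\end{equation}
Moreover, $\rr$ is comparable to the $g$-distance to the metric boundary.
\end{lemma}
\begin{proof}
If the first claim fails as $\alpha\to0$, point selection gives balls of radius tending to infinity on which $|dU|^2+|d\log w|^2\le4$, with value $1$ at the center. Elliptic estimates on local covers bound all derivatives. By Bochner's formula $\tilde\Delta|dU|^2\ge4|dU|^4-C\alpha$, so $dU\to0$ by the maximum principle. Then $\widetilde\Ric\to0$, and the Cheng--Yau argument gives $d\log w\to0$, a contradiction.

Along a segment with parameter $\varrho=\td$, use the index inequality with the test function $\sqrt\varrho$, cut off on $[\varrho_1/2,\varrho_1]$ and $[\varrho_2/2,\varrho_2]$. It gives
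$$\int_{\varrho_1}^{\varrho_2}\varrho\,(U')^2\,d\varrho\le\big(\tfrac14+C\alpha\big)\log\frac{\varrho_2}{\varrho_1}+C .$$
Hence $|U(\varrho_2)-U(\varrho_1)|\le\frac23\log(\varrho_2/\varrho_1)+C$, which is \eqref{grow}. It follows that the segment has $g$-length at most $C\rr$. The reverse bound on the $g$-distance follows from the bound on $dU$.
\end{proof}

We work with the complete metric $\rr^{-2}g=\td^{-2}\tilde g$. Write $\hat B(x,\varrho)$ for its balls and $d\nu=\rr^{-3}dV_g$ for its volume. By Lemma \ref{curv}, doubling and Poincar\'e inequalities hold on balls of bounded radius, whether or not $G$ is collapsed.

Let $Y$ be the $\tilde g$-area element along segments. By the Riccati inequality, $Y/\td^{\,2+C\alpha}$ is nonincreasing. This has two consequences. First, for any family of segments of positive measure and all small $\epsilon$,
\begin{equation}\label{lower}
\nu\big(\text{the part of the family with }\epsilon\le\td\le2\epsilon\big)\ge c'\epsilon^{C\alpha},
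\end{equation}
where $c'>0$ depends on the family. Second, let $\D$ be a measurable set that contains the segment of almost each of its points. Integrating by parts along segments shows that
\begin{equation}\label{mu}
\int\Xi\,d\mu_\D=\int_\D\big(\td\,\partial_{\td}\Xi+C\alpha\,\Xi\big)\,d\nu,\qquad\Xi\in\mathrm{Lip}_c(G),
\end{equation}
defines a nonnegative measure $\mu_\D$. It includes the flux $Y/\td^{\,2}$ of all segments that end or leave $\D$. For $\D=G$ it is $\mu=\tilde\Delta(1/\td)\,d\tilde V+C\alpha\,\nu$.

Call $x$ \emph{$\epsilon$-annular} if, after rescaling by $\td(x)$, a neighborhood of $x$ is $\epsilon$-close in $C^2$ to the Euclidean annulus $\{\epsilon\le|y|\le1/\epsilon\}$, with $\td$ uniformly $\epsilon$-close to $|y|$ and $U$ within $\epsilon$ of a constant. Let $S_x$ be the sphere $\{|y|=1\}$. Segments cross it only from its \emph{inner} to its \emph{outer} side, and their total flux is close to $4\pi$. We fix a small $\epsilon$ and say simply \emph{annular}.

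\begin{lemma}\label{rigid}
For every $\epsilon$ there are $\varrho_1,c,\alpha_0>0$ such that, if $\alpha\le\alpha_0$ and $\mu(\hat B(x,\varrho_1))\le c\,\nu(\hat B(x,1))$, then $x$ is $\epsilon$-annular.
\end{lemma}
\begin{proof}
Suppose not, and rescale so that $\td(x)=W(x)=1$. At points within bounded distance of $x$, pull back to a small ball in the tangent space by the exponential map. These local covers converge smoothly to static vacuum metrics. On the limits $|\nabla\td|=1$ and $1/\td$ is harmonic, so $\td$ is smooth and $\tilde\Delta\td=2/\td$. Bochner's formula shows that the limit metric is locally a cone with radius $\td$. The Ricci tensor of a three-dimensional cone has rank $0$ or $2$, while $2\,dU^2$ has rank at most $1$. So the cone is flat and $U$ is constant.

Now smooth $\td$ by averaging over small balls in the tangent spaces. This commutes with local isometries, so near $x$ the level sets of the smoothed function have Gauss curvature close to $1$, within any bounded distance. By Bonnet--Myers the level component at $x$ is closed. It is two-sided, so it is a sphere, and it is nearly round by Klingenberg's estimate. Hence $x$ is $\epsilon$-annular, a contradiction.
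\end{proof}

\begin{prop}\label{hardy}
There are $a\in(0,1)$ and $C$ with the following property. Let $\mathcal S$ be a family of separating spheres $S_x$, such that every segment ending on the outer side of one of them crosses it. Let $G'$ be the complement of the union of their outer sides. Let $\psi\ge0$ be Lipschitz with compact support, vanishing on $\hat B(x,1)$ for each annular $x$ with $S_x\notin\mathcal S$. Put $\Phi=\min(1,\rr/r_1)^a$ for some $r_1>0$. Then for all $r_2>0$,
$$\int_{G'\cap\{\rr\le r_2/C\}}\psi^3\Phi\,d\nu\le C\int_{\{\rr\le Cr_2\}}|\nabla\psi|^3\Phi\,dV_g .$$
\end{prop}
\begin{proof}
Let $\D$ be the set of points of $G'$ such that $\rr<r_2$ on their entire segment. By \eqref{grow} it contains $G'\cap\{\rr\le r_2/C\}$, up to a null set. We claim that for some $\varrho_2$, and all $x\in\D$ such that $\psi\not\equiv0$ on $\hat B(x,1)$,
\begin{equation}\label{gain}
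\mu_\D(\hat B(x,\varrho_2))\ge c\,\nu(\D\cap\hat B(x,1)).
\end{equation}
If $\rr(x)$ is comparable to $r_2$, then by \eqref{grow} all segments through $\hat B(x,1)$ end or leave $\D$ within bounded distance, and their flux gives \eqref{gain}. If $x$ is within bounded distance of $\partial G'$, then the flux leaving through the nearest sphere of $\mathcal S$ gives \eqref{gain}. In the remaining case $x$ is not annular and $\mu_\D=\mu$ on $\hat B(x,\varrho_1)$, so Lemma \ref{rigid} applies.

Let $\bar\psi$ be the average of $\psi$ on $\hat B(x,2\varrho_2)$. Apply \eqref{mu} to $|\psi-\bar\psi|^3$ times a cutoff, and use the Poincar\'e inequality. This gives
$$\int_{\hat B(x,\varrho_2)}|\psi-\bar\psi|^3\,d(\mu_\D+\nu)\le C\int_{\hat B(x,2\varrho_2)}|\nabla\psi|^3\,dV_g .$$
Combine this with \eqref{gain} and sum over a net. Since $\Phi$ is comparable on these balls, we get
$$\int_\D\psi^3\Phi\,d\nu\le C\int\psi^3\Phi\,d\mu_\D+C\int_{\{\rr\le Cr_2\}}|\nabla\psi|^3\Phi\,dV_g .$$
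By \eqref{mu}, the first integral on the right is at most $C\int_\D\big((a+\alpha)\psi^3+\psi^2\rr|\nabla\psi|\big)\Phi\,d\nu$. For small $a$ and $\alpha$, Young's inequality completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_proof}

\subsection{A uniform estimate}
Let $G$ be the limit from section \ref{sec_el}, and let $\mathcal S$ be the family of annular spheres on which $w\ge3\alpha$. Let $S\in\mathcal S$. Its free side has only exceptional boundary points, and $w>2\alpha$ there by Lemma \ref{minp}. So by \eqref{exc}, the part of the free side with $\rr\le r$ has $\nu$-measure $O(r)$. By \eqref{grow} and \eqref{lower}, segments issuing from this side form a null set, since $C\alpha<\frac13$. As $S$ is crossed outward by a set of segments of positive measure, we conclude:
\begin{equation}\label{sides}
\text{$P$ lies on the inner side of $S$, and the closed outer side is complete.}
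\end{equation}
In particular Proposition \ref{hardy} applies to $\mathcal S$.

\begin{lemma}\label{count}
Let $t>0$. If $\alpha\le ct$ and $\ell$ is small in terms of $\alpha$, then
$$\nu\big(G'\cap\{f\ge t,\ \rr\ge\sqrt\ell\}\big)\le C(t),$$
where $C(t)$ depends only on $t$ and $\Omega$.
\end{lemma}
\begin{proof}
Take $r_1=\sqrt\ell$ and $\psi=\eta(f)\,\zeta(d_P/\ell)$. Here $\eta$ increases from $0$ to $1$ on $[t/2,t]$, and $\zeta$ does so on $[5,6]$. By Lemma \ref{curv}, $w$ is comparable on balls of bounded radius, so $\psi$ vanishes near all annular spheres not in $\mathcal S$.

To obtain compact support, multiply $\psi$ by two more cutoffs. One at distance $r$ from the exceptional boundary adds $O(r)$ to $\int|\nabla\psi|^3$, by \eqref{exc}. One at large $g$-distance from the base point adds $o(1)$, because $\operatorname{supp}\psi\cap\{\rr\le Cr_2\}$ has finite volume by \eqref{tubeP} and \eqref{exc}. So both can be removed, and we may then let $r_2\to\infty$. It remains to bound $\int|\nabla\psi|^3\Phi$.

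Where $\zeta'\ne0$ we have $\rr\le C\ell$, so $\Phi\le C\ell^{a/2}$. By \eqref{tubeP} the contribution of $\nabla\zeta$ is at most
$$C\ell^{a/2}(1+\ell D)\le C\ell^{a/2-\gamma}.$$
Where $|\nabla f|\le2|\nabla\varphi|$, the contribution of $\nabla\eta$ is at most $C(t)$, by \eqref{phi3}. Elsewhere $\nabla f=\nabla w$ and $|\nabla w|\le2|\nabla\omega|$. Since $\rr|\nabla w|\le C$, we have $\Phi\le C(\sqrt\ell\,|\nabla w|)^{-a}$. By H\"older's inequality, Lemma \ref{harvest} and \eqref{Dbound}, this part contributes at most
$$C\ell^{-a/2}\int_{\{|\nabla w|\le2|\nabla\omega|\}}|\nabla w|^{3-a}\le C\ell^{-a/2}\,\ell^{(1+a)/2}D^{(1-a)/2}\le C\ell^{a/2-\gamma}.$$
As $\gamma=a/4$, both errors tend to $0$ with $\ell$.
\end{proof}

\subsection{The limit}
Take $\alpha_j\to0$. Choose $\ell_j$ so small that Lemma \ref{count} holds for all $t\ge\alpha_j/c$, and so that $\int|\nabla\omega|^2\to0$. Let $(G_j,p_j)$ be the resulting manifolds, with $W(p_j)=1$. Each contains a nearly Euclidean ball of radius $K$ at $p_j$. By Lemma \ref{curv}, a subsequence converges smoothly, at positive distance from the boundary, to a connected static vacuum manifold $(N,g,V)$. By Lemma \ref{base}, $f$ and $\varphi$ have the same harmonic limit, which we call $\varphi$.

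The sets $E_n$ give a set $E\subset\{\varphi\ge\frac14\}$ of bounded perimeter in $N$, whose relatively compact subsets satisfy the isoperimetric inequality. Suppose this inequality holds for all bounded subsets of $E$. Then $v(r)=\vol(E\cap B(p,r))$ satisfies $v^{2/3}\le C(v'+1)$, and $v(K/2)\ge cK^3$. Hence, for $K$ large,
\begin{equation}\label{cubic}
v(r)\ge cr^3\qquad\text{for all }r\ge K .
\end{equation}
If $\rr(p_j)\to\infty$, then $N$ is complete and flat, so \eqref{cubic} holds and $N=\R^3$. This contradicts $\rho(p_n)=K$. Thus $\rr(p_j)$ is bounded, and $N$ is incomplete.

We claim that for each $t>0$,
\begin{equation}\label{decomp}
\begin{gathered}
\{\varphi>t\}\subset N\text{ is covered by a set of finite $\nu$-measure}\\
\text{and finitely many complete outer sides of annular spheres.}
\end{gathered}
\end{equation}
Consider a sphere of $\mathcal S$ with $p_j$ on its outer side. It is at bounded distance from $p_j$, since $\rr(p_j)$ is bounded. Its area is bounded below. This follows from \eqref{sides} and the lower bound for $A$ if the outer side is unbounded in $M_n$, and from the isoperimetric inequality for $E_n$ if it is bounded. So every outer side that is visible in the limit is bounded by a sphere that persists in the limit. The unbounded outer sides are essentially nested, and one of them suffices. If a bounded outer side meets $\{\varphi>t\}$, then $\varphi\ge ct$ near its sphere, by the maximum principle and Harnack's inequality. Each sphere on $\partial G_j'$ is adjacent to a definite $\nu$-measure of $G_j'$. Lemma \ref{count} therefore bounds the number of these spheres, and \eqref{decomp} follows.

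By \eqref{grow}, the set $\{d\le1\}$ is compact in a closed outer side. Hence \eqref{decomp} proves (iii). By \eqref{lower} with $\alpha=0$ we have $\nu\{d<1\}=\infty$, so $\inf\varphi=0$. In particular $\varphi$ is not constant, and $0<\varphi<1$. By (iii), $\vol(E\cap\{d<\epsilon\})=O(\epsilon^3)$. So we can cut off near the boundary at no cost in perimeter, and \eqref{cubic} holds.

\subsection{The end}
Since $\rr\le Cr$ on $B(p,r)$, \eqref{cubic} implies $\nu(E)=\infty$. By \eqref{decomp}, some outer side $N_1$ has $\nu(E\cap N_1)=\infty$. Now $\alpha=0$, so $\mu(N_1)$ is at most the flux entering $N_1$, which is finite. By Lemma \ref{rigid}, the non-annular points of $N_1$ have finite $\nu$-measure. An annular point far out in $N_1$ has $\nu(\hat B(x,1))\ge c$, and the $\mu$-measure near it is small. By Lemma \ref{rigid} again, it is $\epsilon$-annular with $\epsilon\to0$, and this property propagates outward. So such points lie on ends diffeomorphic to $\R^3$ minus a ball. There are finitely many of these ends, as each carries flux $4\pi$, and one of them contains infinite volume of $E$.

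On this end $V^2g$ is complete, so it is AF by Reiris's theorem \cite{Re}. We normalize $V\to1$ there. Since $\int_E(1-\varphi)^6<\infty$, we have $\varphi=1-c_\infty/|x|+o(|x|^{-1})$, with $c_\infty>0$. A large sphere in this end has $P$ on its inner side, by \eqref{sides}. Its outer side is the unbounded one in $M_n$, because a bounded side would contain only a bounded volume of $E_n$.

Choose $n=n(j)$ so large that $M_n$ approximates $G_j$ on larger and larger compact sets. Make $M_n$ admissible by Proposition \ref{states}(a), which changes nothing outside $P_n$, and call the result $(M_j,g_j)$. Then $m(g_j)\to m_B(\Omega)$, $|\partial P_j|\to|\Sigma|$, and (i) holds.

\subsection{The mass}
Let $m_N$ be the mass of the end. The capacities of the $P_j$ converge to $c_\infty$, being fluxes through a fixed large sphere. For $t$ near $1$, the maximum principle confines the level set $\{\varphi_j=t\}$ to a fixed annulus in the end, where $\varphi_j\to\varphi$ in $C^1$. Pass to the limit in \eqref{miao}, and then let $t\to1$. This gives $m_N\le m_B(\Omega)$.

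For the reverse inequality we attach the end of $N$ to $M_n$. Fix $t_1<t_2$ near $1$ and a small $\epsilon>0$. Put $u=1-\epsilon\phi(\varphi)$, where $\phi$ is convex, vanishes on $[0,t_1]$, is strictly convex on $(t_1,t_2)$, and is linear afterwards. On each of $M_n$, $G_j$ and $N$, multiply the metric by $u^4$. This preserves $R\ge0$ and makes $R\ge c\epsilon$ on a fixed annulus.

Within this annulus, interpolate first from $M_n$ to $G_j$ and then from $G_j$ to $N$. The resulting errors in scalar curvature tend to $0$ in $L^2$ as $n\to\infty$ and then $j\to\infty$. We remove them by a conformal factor that solves a Dirichlet problem on the annulus and is cut off away from the errors. The cutoff terms are uniformly small and are absorbed by $R\ge c\epsilon$.

The result is an AF space of mass $m_N+O(\epsilon)$ that agrees with $g_n$ on $\{\varphi\le t_1\}$. Its value of $A$ is not smaller. Indeed, a connected minimizing surface reaching $\{\varphi>t_1\}$ either crosses a long, nearly Euclidean annulus or encloses a large sphere, and so has area greater than $|\Sigma|+1$ when $t_1$ is near $1$. By Proposition \ref{states}(a), $m_B(\Omega)\le m_N+O(\epsilon)$. Letting $\epsilon\to0$ proves (ii), and with it Theorem \ref{main}. \qed

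\section{Some conjectures}\label{sec_conj}
The sequence in Theorem \ref{main} is regularized by the Ricci flow. An arbitrary minimizing sequence may contain thin wells and other defects of small capacity, and we expect these to be the only obstruction to its convergence.

\begin{conj}
Every mass-minimizing sequence of admissible extensions has a subsequence for which the conclusions of Theorem \ref{main} hold, with $C^0$ convergence, after the further removal of sets whose capacities tend to zero.
\end{conj}

Theorem \ref{main} also gives a candidate for the minimizer in Bartnik's original conjecture. What remains is a question of boundary regularity. In view of \cite{MS}, a condition that rules out necks is needed.

\begin{conj}
Suppose that, along the sequence in Theorem \ref{main}, the volume of $P_j\setminus\Omega$ tends to zero and $V$ is bounded between positive constants on $N$. Then $N$ is the interior of a smooth manifold with boundary that attains the induced metric and mean curvature of $\Sigma$.
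\end{conj}

\end{document}
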